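# Harmonic models and wired spanning forests are isomorphic Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowen and Li showed that the harmonic model and the wired spanning forest of a residually finite group have the same sofic entropy. We show that the two actions are measurably isomorphic, and that both are Bernoulli, for every finitely generated group that is not virtually cyclic. On transient Cayley graphs the isomorphism between them is explicit. Bernoullicity follows from a general theorem: determinantal processes are relatively Bernoulli over every free ergodic action.

## 1. Introduction

Let $\Gamma$ be a countably infinite group with identity $o$. An element $f\in\mathbb Z\Gamma$ is *well-balanced* if $f=d-\sum_{j=1}^d s_j$, where $s_1,\dots,s_d\ne o$ generate $\Gamma$ and $s_{\bar j}=s_j^{-1}$ for an involution $j\mapsto\bar j$. Repetitions are allowed. The Cayley graph has directed edges $(v,j)$ from $v$ to $vs_j$, with reverse $(vs_j,\bar j)$. Its Laplacian is $\Delta h(v)=\sum_j(h(v)-h(vs_j))$.

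Left translation gives two probability-measure-preserving (p.m.p.) actions:

- the *harmonic model* $X_f=\{x\in(\mathbb R/\mathbb Z)^\Gamma:\Delta x=0\}$, with Haar measure;
- the *wired uniform spanning forest* $T$ of the Cayley graph.

### Previous results

Bowen and Li [BL] proved that, for residually finite $\Gamma$, both actions have sofic entropy $\log\det f$, where $\det$ is the Fuglede–Kadison determinant. Li and Thom [LiT] and Hayes [H1] extended the determinant formula to principal algebraic actions of amenable and of sofic groups, respectively. Mészáros [M] computed the sofic entropy of invariant determinantal processes, a class that includes $T$.

Less is known about isomorphism.

- Over amenable groups, $T$ is Bernoulli [LT]. Over $\mathbb Z^k$ with $k\ge2$, so is $X_f$ [RS].
- Lind and Schmidt [LS] and Li and Liu [LL] found Bernoulli principal actions of nonamenable groups, and Hayes [H2] found factors of Bernoulli shifts. Their order conditions on the support exclude symmetric $f$.
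- A 2026 preprint of OpenAI [O] shows that invariant determinantal processes on any countable group are factors of Bernoulli shifts. Over nonamenable groups such factors need not be Bernoulli [P].

### New results

**Theorem A.** *Let $f\in\mathbb Z\Gamma$ be well-balanced.*

1. *If $\Gamma$ is not virtually cyclic, then $X_f$ and $T$ are isomorphic to each other and to a Bernoulli shift whose base has finite Shannon entropy. If $\Gamma$ is sofic, this entropy is $\log\det f$.*
2. *If $\Gamma$ is virtually cyclic, they are not isomorphic.*

For sofic groups, part 1 implies that both actions have Rokhlin entropy $\log\det f$. This answers, for these harmonic models, a question of Bowen [B2] about principal algebraic actions. For nonsofic groups we do not identify the base entropy.

The Cayley graph is transient unless $\Gamma$ is virtually $\mathbb Z$ or $\mathbb Z^2$. In the transient case let $G$ be the Green function, normalized by $\Delta G(\cdot,w)=\delta_w$. Every tree of $T$ then has one end. Let $(w,\rho(w))$ be the edge of $T$ leading from $w$ towards that end, and put $c_j=\mathbb P(\rho(o)\ge j)$.

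**Theorem B.** *In the transient case the series*
$$\xi(v)=\sum_{w\in\Gamma}\sum_{j=1}^d\big(1_{\{\rho(w)\ge j\}}-c_j\big)\big(G(v,w)-G(v,ws_j)\big)$$
*converges in $L^2$, and $\Phi(\rho)=\xi \bmod 1$ is an isomorphism from the wired spanning forest to $X_f$.*

A random element $X\in\{0,1\}^E$ is *determinantal* with kernel $Q$, a positive contraction of $\ell^2(E)$, if $\mathbb P(X_F\equiv1)=\det Q|_{F\times F}$ for all finite $F$.

**Theorem C.** *Let $\Gamma\curvearrowright Z$ be a free ergodic p.m.p. action and let $E=\Gamma\times S$ with $S$ finite. Suppose that, given $Z=z$, the process $X\in\{0,1\}^E$ is determinantal with kernel $Q_z$, where $z\mapsto Q_z$ is measurable and equivariant. Then $(Z,X)$ is isomorphic, by a map fixing $Z$, to the product of $Z$ with a Bernoulli shift of finite, possibly zero, base entropy.*

### Sources of ideas

Theorem B combines the rotor-router action on spanning trees [HLMPPW] with the use of homoclinic points in [SV, H2].

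Theorem C uses the Baire category method of Burton and Rothstein (see [BKS]), random coding as in [W], and a derandomization from [AW]. Random orders and dimension counts for conditioned determinantal processes appear in [M]. Recovering a process from its innovations is the method of [NSZ, O]. Recoding along an ergodic element of the full group follows [Se].

## 2. Facts about the forest

**(F1)** $T$ is determinantal. Its kernel is the projection onto the closure of the gradients of finitely supported functions. It is tail trivial, hence mixing [BLPS, Theorems 7.8 and 8.3].

**(F2)** If $\Gamma$ is not virtually cyclic, every tree of $T$ has one end [BLPS, Theorem 10.1].

In that case we identify $T$ with the *rotor configuration* $\rho\in\{1,\dots,d\}^\Gamma$, whose law we call $\mu$. The *ray* of $v$ is the path from $v$ that follows the rotors. The *past* of $v$ is the finite set of vertices whose rays contain $v$.

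For finite $\Lambda\subset\Gamma$, let $\mathcal T_\Lambda$ be the set of acyclic rotor configurations on $\Lambda$. These are the spanning trees of the wired graph, oriented towards the boundary. The uniform measures $\mu_\Lambda$ on $\mathcal T_\Lambda$ converge weakly to $\mu$, because the finite side of an edge is detected in a finite window.

**(F3)** Let $q(\rho,v)$ be measurable, with $q(g\rho,gv)=q(\rho,v)$. If $q$ is almost surely constant on each tree, then it is almost surely constant.

This is the indistinguishability theorem of Hutchcroft and Nachmias [HN], combined with ergodicity. Their theorem holds for unimodular networks. To apply it to properties that are only $\Gamma$-invariant, replace each edge by a path of three edges whose resistances sum to $1$ and encode its label and direction. The paths entirely contained in the new forest form a copy of $T$.

## 3. Proof of Theorem B

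Assume the graph is transient. The function $G$ is symmetric and invariant. The function $G(\cdot,o)$ has finite Dirichlet energy, and it vanishes at infinity [BL, §4].

Put $N_j(a)=\lfloor(a-j)/d\rfloor+1$, so that $\sum_{j=1}^dN_j(a)=a$. For $n:\Gamma\to\mathbb Z$ define
$$Dn(v)=n(v)-\sum_jN_j\big(n(vs_j^{-1})\big).$$
We have $D0=0$, and the following properties are immediate.

- **(D1)** Raising $n(v)$ by one, to a value congruent to $j$ modulo $d$, adds $\delta_v-\delta_{vs_j}$ to $Dn$. Hence a finite change of $n$ changes $Dn$ by a finitely supported function with sum zero.
- **(D2)** $D(n+dk)=Dn+\Delta k$ for $k:\Gamma\to\mathbb Z$.
- **(D3)** If $Dn^1=\dots=Dn^m=\sigma$, then $D(\min_in^i)\ge\sigma$, since each $N_j$ is nondecreasing.
- **(D4)** If $n$ is an invariant integrable random field, then $\mathbb E\,Dn(v)=0$.

### 3.1. The factor map

**Lemma 3.1.** *The series for $\xi(v)$ converges unconditionally in $L^2$, and $\Delta\xi=D\rho$. Thus $\Phi$ is an equivariant map into $X_f$.*

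*Proof.* Write $\nabla_j(w,w')=G(w,w')-G(ws_j,w')$. By invariance, the sum of $\nabla_j(w,w')^2$ over either variable is bounded by the energy of $G(\cdot,o)$.

Apply the directed matrix-tree theorem in $\Lambda$ with weights $1+g_w(j)$, where $g$ is finitely supported, and let $\Lambda\uparrow\Gamma$. This gives
$$\mathbb E\prod_w\big(1+g_w(\rho(w))\big)=\det\Big(\delta_{ww'}+\sum_jg_w(j)\nabla_j(w,w')\Big)_{w,w'\in\operatorname{supp}g}.$$
So for $w\ne w'$, the events $\{\rho(w)=j\}$ and $\{\rho(w')=j'\}$ have covariance $-\nabla_j(w,w')\nabla_{j'}(w',w)$.

By Cauchy–Schwarz the covariance matrix has bounded absolute row sums, so it is bounded on $\ell^2$. The coefficients of the series are square summable, which proves convergence. Applying $\Delta$ term by term gives $D\rho$ by (D1), since the terms involving $c_j$ cancel. ∎

The *rotor walk* from $v$ repeatedly advances the rotor at its current position by one modulo $d$ and then follows it. Let $u(w)$ be its number of visits to $w$. If $u$ is finite everywhere, let $\rho^+$ be the final configuration and write $\rho+u=\rho^++dk$, where $0\le k\le u$. By (D1) and (D2),
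$$D\rho^++\Delta k=D\rho+\delta_v.\tag{3.1}$$

The next lemma is due to Chan [C1, C2] for simple graphs. We include a proof that allows multiple edges.

**Lemma 3.2.** *If $\rho$ has law $\mu$, then $\mathbb E\,u(w)\le d\,G(v,w)$ and $\rho^+$ has law $\mu$.*

*Proof.* The walk stopped on leaving $\Lambda$ permutes $\mathcal T_\Lambda$ [HLMPPW, §3]. Identity (3.1) holds for it on $\Lambda$, with $k=0$ outside $\Lambda$. Taking expectations under $\mu_\Lambda$ gives $\mathbb Eu=d\,\mathbb Ek=d\,G_\Lambda(v,\cdot)$, where $G_\Lambda\le G$ is the killed Green function. Any fixed number of steps depends on finitely many rotors, so the first claim follows.

For the second claim it suffices to show, for each $w$, that
$$\lim_{K\uparrow\Gamma}\ \limsup_{\Lambda\uparrow\Gamma}\ \mu_\Lambda(\text{the walk visits }w\text{ after leaving }K)=0.\tag{3.2}$$
Indeed, the final rotors are then uniformly approximated by the rotors at the exit time from $K$, which are local functions of $\rho$.

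At a visit to $w$, erase the rotor at $w$. The rotors at other visited vertices record last exits, so they lead to $w$. We obtain a two-component spanning forest separating $w$ from the boundary, in which the component of $w$ contains every visited vertex.

This forest and the erased rotor determine the rest of the walk, hence $\rho^+$, hence $\rho$. They also determine the time, since a terminating deterministic process never repeats a state. So the probability in (3.2) is at most $d|\mathcal F|/|\mathcal T_\Lambda|$, where $\mathcal F$ consists of those forests in which the component of $w$ is not contained in $K$.

Fix a vertex $y$ and a path of length $\ell$ from $w$ to $y$. By the matrix-tree theorem, exactly $G_\Lambda(y,w)|\mathcal T_\Lambda|$ of the two-component forests join $y$ to $w$. To any other forest in $\mathcal F$, add the first edge of the path that leaves the component of $w$. This operation is at most $\ell$-to-one, and it gives a tree in which some vertex of the path has its past not contained in $K$. Hence the probability is at most
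$$d\,G(y,w)+d\ell\,\mu_\Lambda(\text{some vertex of the path has past}\not\subset K).$$
Let $\Lambda\uparrow\Gamma$, then $K\uparrow\Gamma$, then $y\to\infty$. ∎

**Lemma 3.3.** *Almost surely $\xi(\rho^+)+k=\xi(\rho)+G(\cdot,v)$. The law of $\Phi(\rho)$ is Haar measure.*

*Proof.* Let $\phi$ be the difference of the two sides. It is harmonic by (3.1), so $\mathbb E|\phi|$ is subharmonic.

As $w\to\infty$, we have $\mathbb Ek(w)\to0$, and $\rho^+=\rho$ on any ball of fixed radius around $w$ with probability tending to one. Both configurations have law $\mu$, and $\xi(w)$ is approximated in $L^2$, uniformly in $w$, by bounded functions of such balls. Hence $\mathbb E|\phi(w)|\to0$. The maximum principle gives $\phi=0$.

The law of $\Phi(\rho)$ is therefore invariant under translation by each $G(\cdot,v)$. Suppose its Fourier coefficient at a finitely supported $\alpha:\Gamma\to\mathbb Z$ is nonzero. Then $G\alpha$ is integer-valued. It vanishes at infinity, so it is finitely supported. Thus $\alpha=\Delta G\alpha$ is the trivial character of $X_f$. ∎

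### 3.2. Injectivity

Define the *lift* $n=\rho-d\lfloor\xi\rfloor$. It is equivariant, integrable and congruent to $\rho$ modulo $d$. By (D2), $Dn=\Delta(\xi-\lfloor\xi\rfloor)$, which depends only on $x=\Phi(\rho)$.

Let $\rho^1,\dots,\rho^m$ be conditionally independent copies of $\rho$ given $x$. Their lifts $n^i$ have a common value $\sigma=Dn^i$. By (D3) and (D4),
$$D\big(\min_{i\in J}n^i\big)=\sigma\quad\text{for every nonempty }J\subset\{1,\dots,m\}.\tag{3.3}$$

**Step 1.** *If $n^1(w)>n^2(w)$ and $j=\rho^1(w)$, then $n^1(ws_j)>n^2(ws_j)$.*

Otherwise $\underline n=\min(n^1,n^2)$ agrees with $n^1$ at $ws_j$. Since $n^1(w)\equiv j$ modulo $d$, we have $N_j(\underline n(w))<N_j(n^1(w))$. Then $D\underline n(ws_j)>Dn^1(ws_j)$, contradicting (3.3).

**Step 2.** *Almost surely there is an $i$ such that $n^i=\min_ln^l$ on the entire ray of $o$ in $\rho^i$.*

Run the rotor walk from $o$ in each copy. This preserves $\mu$ and translates $x$ by a fixed element, so it preserves the joint law of the copies. By Lemma 3.3, the new lifts are $n^i+u^i$ plus a function that depends only on $x$. It therefore suffices to prove the claim for the functions $n^i+u^i$ and the rays $\gamma^i$ of $o$ in the final configurations.

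Fix one copy and write its ray as $v_0,v_1,\dots$. The ray follows last exits, so the times of the last visits to $v_0,v_1,\dots$ increase. Let $u_r$ count the visits strictly before the last visit to $v_r$, and put
$$n_r=n+u_r-1_{\{v_0,\dots,v_{r-1}\}}.$$
This is a finite modification of $n$. By (D1),
$$Dn_r=\sigma+\delta_o-\delta_{v_r}-\sum_{l<r}(\delta_{v_l}-\delta_{v_{l+1}})=\sigma.$$

The function $D(\min_in_r^i)-\sigma$ is nonnegative by (D3). It has sum zero by (D1) and (3.3), so it vanishes. Letting $r\to\infty$ gives
$$D\Big(\min_i\big(n^i+u^i-1_{\gamma^i}\big)\Big)=\sigma.$$
On the other hand, (D3) gives $D(\min_i(n^i+u^i))\ge\sigma+\delta_o$. By (D1), these two minima differ at infinitely many vertices.

At each such vertex, some $\gamma^i$ passes through it and $n^i+u^i$ attains the minimum there. Some index $i$ occurs infinitely often. By Step 1, this $n^i+u^i$ attains the minimum on all of $\gamma^i$.

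**Step 3.** Let $q(\rho^1,v)$ be the conditional probability, given $\rho^1$, that $n^1\le n^2$ on the ray of $v$ in $\rho^1$. By Step 1 this event depends only on the tail of the ray. So $q$ is constant on trees, and by (F3) it is a constant.

Given $\rho^1$, the other copies are independent. Step 2 and symmetry give $q^{m-1}\ge1/m$ for every $m$, so $q=1$. Thus $n^1\le n^2$ everywhere, and by symmetry $n^1=n^2$.

Hence $\rho^1=\rho^2$ almost surely, so $\rho$ is a function of $x$. This proves Theorem B. ∎

## 4. Preliminaries for Theorem C

In Sections 4 and 5, entropy $H$ and mutual information $I$ are measured in bits. A subscript $z$ indicates conditioning on $Z=z$, and $X_A$ is the restriction of $X$ to $A$. Distances between laws are $\ell^1$ distances. The *density* of an invariant random set $A\subset E$ is $\mathbb E|A\cap(\{o\}\times S)|$.

Write $[F]$ for the projection onto $\ell^2(F)$. We use three facts from [L, §§6–8].

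- Determinantal measures are tail trivial.
- The process with kernel $Q$ is the restriction to the first copy of $E$ of the process on $E\sqcup E$ with projection kernel $\begin{pmatrix}Q&\sqrt{Q(1-Q)}\\ \sqrt{Q(1-Q)}&1-Q\end{pmatrix}$.
- Suppose the kernel $P$ is a projection, and condition on $X=1$ on $F_1$ and $X=0$ on $F_0$, for finite disjoint sets. On the remaining sites, the conditional law is determinantal with kernel the compression of
$$\Pi(F_1,F_0)=(P\wedge[F_1]^\perp)\vee[F_0]=(P\vee[F_0])\wedge[F_1]^\perp.\tag{4.1}$$

**Lemma 4.1.** *If $X$ is determinantal and $b\subset E$ is finite, then along any finite exhaustion $K_n\uparrow E$,*
$$\sup_{A\subset K_n}I(X_b;X_{K_n^c}\mid X_A)\longrightarrow0.$$

*Proof.* Weak limits of determinantal measures are determinantal, because positive contractions are compact in the weak operator topology. By martingale convergence, the law of $X$ given $X_A$ is therefore almost surely determinantal, for any $A\subset E$. It is thus tail trivial. Hence both $H(X_b\mid X_{A\cup K_j^c})$ and $H(X_b\mid X_{A\cap K_j})$ tend to $H(X_b\mid X_A)$.

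Given $A_n\subset K_n$, pass to a subsequence along which $A_n\to A$ pointwise. For fixed $j$ and large $n$,
$$I(X_b;X_{K_n^c}\mid X_{A_n})\le H(X_b\mid X_{A\cap K_j})-H(X_b\mid X_{A\cup K_j^c}).$$
Now let $j\to\infty$. ∎

On any p.m.p. action, the bounded equivariant random operators on $\ell^2(E)$ form a finite von Neumann algebra, with faithful trace
$$\operatorname{Tr}\Theta=\mathbb E\sum_{e\in\{o\}\times S}\Theta(e,e).$$
Its projections satisfy $\operatorname{Tr}(p\vee q)+\operatorname{Tr}(p\wedge q)=\operatorname{Tr}p+\operatorname{Tr}q$. Consequently they satisfy the modular law: $(p\wedge r)\vee q=(p\vee q)\wedge r$ whenever $q\le r$.

**Lemma 4.2.** *Let $(Z,X)$ be as in Theorem C, with $Z$ any p.m.p. action. Let $A\subset E$ be jointly invariant with $(Z,X)$ and conditionally independent of $X$ given $Z$.*

1. *Given $(Z,A,X_A)$, the process $X_{A^c}$ is determinantal with a measurable equivariant kernel $Q^X$.*
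2. *Suppose $(Z,A,X,X')$ is invariant and $(Z,A,X')$ has the law of $(Z,A,X)$. Let $\beta$ be the density of $\{e\in A:X_e\ne X'_e\}$. Then there is an equivariant $\Theta\ge0$ with $-\Theta\le Q^X-Q^{X'}\le\Theta$ and $\operatorname{Tr}\Theta\le2\beta$.*

*Proof.* By dilation we may assume that the kernel is a projection $P$. Let $F_i=\{e\in A:X_e=i\}$. The two expressions in (4.1) still agree, by the modular law. With $F_i^n=F_i\cap K_n$,
$$(P\wedge[F_1]^\perp)\vee[F_0^n]\ \le\ \Pi(F_1^n,F_0^n)\ \le\ (P\vee[F_0])\wedge[F_1^n]^\perp.$$
Both outer terms converge to $\Pi(F_1,F_0)$. Martingale convergence proves part 1.

For part 2, define $F_i'$ from $X'$. Both $\Pi(F_1,F_0)$ and $\Pi(F_1',F_0')$ lie between
$$\Pi(F_1\cup F_1',\,F_0\cap F_0')\quad\text{and}\quad\Pi(F_1\cap F_1',\,F_0\cup F_0').$$
Enlarging one argument of $\Pi$ by a set of density $\beta$ changes the trace by at most $\beta$. Let $\Theta$ be the difference of these two projections, compressed to the original sites outside $A$. ∎

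**Lemma 4.3** (compare [AW]). *Let $Z$ be free, and let $B=(B_e)_{e\in E}$ be i.i.d. and independent of $Z$. Let $F_1,\dots,F_n$ be bounded measurable functions of $(z,B)$ that, for each $z$, depend on finitely many coordinates of $B$. Then some equivariant function $B'$ of $Z$ makes all the numbers $|\mathbb EF_i(Z,B')-\mathbb EF_i(Z,B)|$ as small as desired.*

*Proof.* After discarding a small set of $z$, assume that only coordinates in $K\times S$ matter, with $K$ finite. Choose a finite partition of $Z$ so fine that, for independent $z,z'$, the points $g^{-1}z$ and $g^{-1}z'$ with $g\in K$ lie in distinct cells with probability close to one.

Assign independent copies of $B|_{\{o\}\times S}$ to the cells. Define $B'$ on $\{g\}\times S$ using the cell of $g^{-1}z$. As a function of this assignment, $\int F_i(z,B'(z))\,dz$ has mean close to $\mathbb EF_i(Z,B)$ and variance close to zero. Apply Chebyshev's inequality. ∎

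**Lemma 4.4.** *Let $\alpha,\beta$ be laws on finite sets, and let $(\nu_a)$ be independent random laws with $\sum_a\alpha(a)\mathbb E\nu_a=\beta$. For $c,c'>0$,*
$$\mathbb E\Big\|\sum_a\alpha(a)\nu_a-\beta\Big\|_1\le\sqrt{c/c'}+2\alpha\{a:\alpha(a)>c\}+2\beta\{y:\beta(y)<c'\}.$$

*Proof.* The last two terms bound the contributions of the exceptional $a$ and $y$. At any other $y$, the sum over the remaining $a$ has variance at most $c\beta(y)\le(c/c')\beta(y)^2$. Sum the standard deviations. ∎

## 5. Proof of Theorem C

We define joinings of $(Z,X)$ with fields of fair bits. We then show that, for a generic joining in their closure, $X$ and the bits determine each other given $Z$.

All constructions are measurable and equivariant. Since $Z$ is free, the sites $(g,s)$ can be ordered equivariantly, by applying a Borel linear order to $(g^{-1}z,s)$. We use this order for all finite choices.

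### 5.1. Innovations

A *staged partition* is a $Z$-measurable partition of $E$ into *blocks* of size at most some constant $L$, with a *stage* $k(b)\in\{1,\dots,m\}$ for each block $b$.

Give the blocks independent uniform times $t_b\in[0,1]$, independently of $X$ given $Z$. Order the blocks lexicographically by $(k(b),t_b)$. Let $p_b$ be the law of $X_b$ given $Z$, $t$ and the values $X_{<b}$ on earlier blocks.

For a law $p$ on $\{0,1\}^b$, let $\chi_p:[0,1]\to\{0,1\}^b$ be its quantile map. Then
$$\operatorname{Leb}\{\chi_p\ne\chi_{p'}\}\le2^{|b|}\|p-p'\|_1.\tag{5.1}$$
Given $(Z,t,X)$, choose the *innovations* $U_b$ independently and uniformly in $\chi_{p_b}^{-1}(X_b)$. Given $(Z,t)$, the variable $U_b$ is then uniform on $[0,1]$ and independent of $(X_{<b},U_{<b})$.

**Lemma 5.1.** *The restriction of $X$ to the stages $\le k$ is a function of $Z$, $t$ and the innovations of those stages.*

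*Proof.* Fix $(z,t)$ and an initial segment $A$ of the order. Revealing finitely many later innovations in order shows that the innovations outside $A$ are i.i.d. and independent of $(X_A,U_A)$. Also, the law of $(X_A,U_A)$ depends on $t$ only through $A$ and its order.

Let $X,X'$ be conditionally independent copies given $(Z,t,U)$. The conditional law of $X_A$ depends on $U$ only through $U_A$. So both statements above also hold for $(X_A,X'_A,U_A)$, and it suffices to prove $X=X'$.

Assume that $X=X'$ on the stages below $k$. Let $A_r$ consist of those stages and the blocks of stage $k$ with $t_b<r$. Let $\beta(r)$ be the density of disagreements in $A_r$.

For a block $b$ outside $A_r$, let $\phi_b(r)$ be the distance between the law of $X_b$ given $X_{A_r}$ and the law of $X'_b$ given $X'_{A_r}$. Cylinder probabilities are polynomials in the kernel, so Lemma 4.2 gives
$$\phi_b(r)\le C\sum_{e\in b}\Theta(e,e),$$
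with $C$ depending only on $L$. Write $b(e)$ for the block of $e$. By mass transport,
$$\mathbb E\sum_{e\in\{o\}\times S}1_{\{e\notin A_r\}}\,\phi_{b(e)}(r)\le2CL\,\beta(r).$$

For a block of stage $k$, the law of $(A_r,X_{A_r},X'_{A_r})$ given $t_b=r$ equals its law given $t_b\ge r$. Given $t_b=r$ and these data, (5.1) shows that $X_b\ne X'_b$ has probability at most $2^L\phi_b(r)$. Therefore
$$\beta(r)\le2^{L+1}CL\int_0^r\frac{\beta(s)}{1-s}\,ds.$$
Gronwall's inequality gives $\beta(r)=0$ for all $r<1$, which completes the induction. ∎

### 5.2. Schemes

Let $A(b)$ be the union of all blocks other than $b$ whose stage is at most $k(b)$. A *scheme* is a staged partition with the following $Z$-measurable data.

- For each block, a finite *window* $W_b$ contained in the stages below $k(b)$.
- Disjoint sets of *positions* $R_b\subset E\times\{1,\dots,J\}$, for some constant $J$, satisfying
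$$|R_b|\le H_z(X_b\mid X_{A(b)}).\tag{5.2}$$
- Maps $\psi_b:[0,1]\times\{0,1\}^{W_b}\to\{0,1\}^{R_b}$ such that each $\psi_b(\cdot,w)$ sends Lebesgue measure to the uniform law.

A scheme defines $Y\in\{0,1,*\}^{E\times\mathbb N}$. It equals $Y_b=\psi_b(U_b,X_{W_b})$ on $R_b$ and $*$ elsewhere. Each $Y_b$ is uniform given everything earlier. Hence, given $Z$, the bits of $Y$ are independent and fair. Since $|R_b|\le|b|$, mass transport shows that there are on average at most $|S|$ bits per group element.

Consider the invariant laws of $(Z,X,Y)$ that extend the law of $(Z,X)$. A *test* is a bounded measurable function of $(Z,X)$ and finitely many coordinates of $Y$. Expectations of tests define a compact metrizable topology on these laws. Let $\mathcal J$ be the closure of the laws of schemes. It is nonempty, since a scheme may have no bits.

**Proposition 5.2.** *Fix $\varepsilon>0$, a position $a\in E\times\mathbb N$ and a site $e\in E$. Each of the following properties holds on a dense subset of $\mathcal J$.*

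- *(a) $Y_a$ equals a function of $(Z,X)$ with probability greater than $1-\varepsilon$.*
- *(b) $X_e$ equals a function of $Z$ and finitely many coordinates of $Y$ with probability greater than $1-\varepsilon$.*

*Proof of Theorem C from the proposition.* Both properties are open. So is the property that $1_{\{Y_a=*\}}$ equals a function of $Z$ with probability greater than $1-\varepsilon$, and every scheme has it. By Baire's theorem, there is a law in $\mathcal J$ for which $\sigma(Z,X)=\sigma(Z,Y)$ and the set $R=\{a:Y_a\ne*\}$ is $Z$-measurable.

Invariance of the law of $(Z,Y)$ under flipping the bit at any one position is a closed condition. So is the bound on the mean number of bits. Thus $(Z,X)$ is isomorphic over $Z$ to a field of independent fair bits on $R$. By ergodicity and the bound, we can move these bits by a $Z$-measurable equivariant injection into $E$. They then occupy sets $\{g\}\times c(g^{-1}z)$ with $c(z)\subset S$.

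Choose an ergodic transformation $\theta$ in the full group of $\Gamma\curvearrowright Z$ [K, Theorem 3.5]. Identifying $g$ with $g^{-1}z$ partitions $\Gamma$ into $\theta$-orbits. Along one orbit, $c$ and the bits form a stationary process. It is a factor of the product of the $c$-process with a finite-alphabet i.i.d. process, and it contains the $c$-process.

By Thouvenot's theorem [T], such an intermediate factor is isomorphic, over the $c$-process, to the product of the $c$-process with an i.i.d. process of finite entropy. Apply this isomorphism on every $\theta$-orbit. The recoding is equivariant and invertible given $Z$. Its output is i.i.d. on $\Gamma$ and independent of $Z$. ∎

### 5.3. Proof of Proposition 5.2

Fix a scheme and finitely many tests. We construct a new scheme with nearly the same test expectations that satisfies (a) or (b).

**Step 1: a decoder that uses extra randomness.** Put
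$$V_b^0=2^{|R_b|}\operatorname{Leb}\{u\le U_b:\psi_b(u,X_{W_b})=Y_b\}.$$
Given $(Z,t)$, the pair $(Y_b,V_b^0)$ is uniform and independent of $X_{<b}$. Together with $Z$ and $X_{W_b}$, it determines $U_b$. By Lemma 5.1 and induction on stages, $X$ is a function of $(Z,t,Y,V^0)$.

Regard $t_b$ and $V^0_b$ as labels on the sites of $b$, and let $\tau_b^0$ and $V_b$ be their first $M_0$ binary digits. For large $M_0$ there is a function $\Xi$ of $Z$ and finitely many coordinates of $(\tau^0,Y,V)$ with $\mathbb P(\Xi\ne X_e)<\varepsilon/2$. In case (b), add $1_{\{\Xi\ne X_e\}}$ to the tests. In case (a), ignore $V$ and $\Xi$ throughout.

Increase $J$ so that $E\times\{1,\dots,J\}$ contains every position read by a test. Constants in $O(\cdot)$ will depend only on $L$, $|S|$ and the tests. By mass transport, changing $(Y_b,V_b)$ on a set of blocks of density $\beta$ changes test expectations by $O(\beta)$.

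**Step 2: parameters.** Fix a small $\eta\in(0,1)$. Let $C_L$ bound $\sum_xp(x)\log_2^2p(x)$ for all laws $p$ on at most $2^L$ points. Choose $N$ so large that $\gamma=\eta^2N/5$ satisfies
$$\gamma\ge1,\qquad2^{-\gamma/2}\le\eta,\qquad C_LN/\gamma^2\le\eta.$$
Then choose $\delta>0$ with $2^{LN}\sqrt{2N\delta}\le\eta$. It matters that $N$ and $\delta$ are chosen before the new windows.

**Step 3: a local model.** For finite $K\subset\Gamma$ containing $o$, put $K_b=\bigcup_{(g,s)\in b}gK\times S$. For $M\ge M_0$, let $\tau_b$ be the first $M$ digits of $t_b$. Call $(k(b),\tau_b)$ the *refined stage* of $b$, and let $W'_b$ be the set of sites in $K_b$ of smaller refined stage.

Let $\pi_b$ be the law of $(X_{W'_b},X_b,Y_b,V_b)$ given $Z$ and $\tau|_{K_b}$. For every value of $\tau|_{K_b}$, the following hold.

- **(P1)** The $X$-marginal of $\pi_b$ is the law of $X_{W'_b\cup b}$ given $Z$.
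- **(P2)** Under $\pi_b$, the pair $(Y_b,V_b)$ is uniform and independent of $X_{W'_b}$.
- **(P3)** $|R_b|\le H_b:=H_z(X_b\mid X_{W'_b})$, by (5.2).

Let $\kappa_b$ be the law of $(Y_b,V_b)$ given $X_{W'_b\cup b}$ under $\pi_b$. In the *local model*, these pairs are drawn independently from the laws $\kappa_b$, given $(Z,\tau,X)$.

In the original scheme the pairs are also independent given $(Z,t,X)$, with laws depending only on $(Z,t,X_{\le b})$. By martingale convergence, $\kappa_b$ converges in mean to this law as $K\uparrow\Gamma$ and $M\to\infty$.

Call $b$ *good* if no other block of its refined stage meets $K_b$, and
$$\sup_{A\subset K_b}I_z(X_b;X_{K_b^c}\mid X_A)<\delta.$$
Using Lemma 4.1, choose $K$ and then $M$ large. We can arrange that blocks which are not good have density less than $\eta$, and that test expectations in the local model differ from the original ones by less than $\eta$.

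These quantities are expectations of functions of $Z$ and finitely many coordinates of $\tau$. By Lemma 4.3, we may replace $\tau$ by an equivariant function of $Z$ and keep these inequalities. From now on, $\tau^0$, $W'_b$, $\pi_b$ and $\kappa_b$ are evaluated at this $\tau$.

**Step 4: the new blocks.** Call $b$ *active* if it is good and $H_b\ge\eta$. By Lemma 4.1 there is a finite $K'\supset K$ such that $I_z(X_{K_b};X_{(K'_b)^c})<\delta$ outside a set of blocks of density less than $\eta$. Set those blocks aside.

Join two blocks if their sets $K'_b$ intersect. This graph has bounded degree, so it has a measurable proper colouring with finitely many colours [KST]. The remaining active blocks of a given colour and refined stage form an empty or infinite family, by mass transport. Partition each such family into groups of size $N$ [KM, Proposition 7.4].

The new staged partition uses the refined stages. Its blocks are the unions $\mathbf b=b_1\cup\dots\cup b_N$ of the groups, together with the ungrouped old blocks. Ungrouped blocks receive no bits.

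For a group, put
$$W_{\mathbf b}=\bigcup_iW'_{b_i},\qquad n=\lfloor(1-\eta)N\rfloor,\qquad r=\Big\lceil\sum_{i\le n}H_{b_i}+2\gamma\Big\rceil.$$
Since $\sum_{i>n}H_{b_i}\ge5\gamma$,
$$\sum_{i\le n}H_{b_i}+2\gamma\ \le\ r\ \le\ \sum_{i\le N}H_{b_i}-2\gamma.\tag{5.3}$$
Let $R_{\mathbf b}$ consist of $R_{b_1},\dots,R_{b_n}$ and enough new positions to have size $r$. This is possible by (P3). Place the new positions over the first site of $\mathbf b$, at the levels immediately above $J$.

Suppose $W_{\mathbf b}\subset A\subset A(\mathbf b)$. Goodness gives $A\cup b_1\cup\dots\cup b_{i-1}\subset W'_{b_i}\cup K_{b_i}^c$, so the chain rule yields
$$H_z(X_{\mathbf b}\mid X_A)\ge\sum_{i\le N}H_{b_i}-N\delta.\tag{5.4}$$
Together with (5.3), this verifies (5.2) for the new blocks.

From now on $t$, $p_{\mathbf b}$ and $U_{\mathbf b}$ refer to the new staged partition. For a configuration $w=(w_i)$ on $W_{\mathbf b}$, let $\hat p_w$ be the product over $i$ of the laws of $X_{b_i}$ given $X_{W'_{b_i}}=w_i$. Here and below, replace any impossible $w_i$ by a fixed possible one.

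With $w=X_{W_{\mathbf b}}$, the expected relative entropy of $p_{\mathbf b}$ with respect to $\hat p_w$ is
$$\sum_iH_{b_i}-H_z(X_{\mathbf b}\mid X_{<\mathbf b})\le N\delta,$$
by (5.4). Put $\hat X=\chi_{\hat p_w}(U_{\mathbf b})$. Pinsker's inequality and (5.1) give, conditionally on $z$,
$$\mathbb E\|p_{\mathbf b}-\hat p_w\|_1\le\eta,\qquad\mathbb P(\hat X\ne X_{\mathbf b})\le\eta.\tag{5.5}$$

By the choice of $K'$, the law of $(X_{W'_{b_i}})_i$ has relative entropy at most $N\delta$ with respect to the product of its marginals. So it is within $\eta$ of that product. Under the product law, $-\log_2\hat p_w(\hat X)$ is a sum of independent terms with means $H_{b_i}$ and variances at most $C_L$. Chebyshev's inequality and (5.3) show that, with probability $1-O(\eta)$,
$$\hat p_w(\hat X)\le2^{-r-\gamma},\qquad\hat p_w(\hat X_{\le n})\ge2^{-r+\gamma}.\tag{5.6}$$
The second expression refers to the marginal on $b_1,\dots,b_n$.

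**Step 5: random codes.** Define a law $\Sigma_w$ for $(\hat X,\mathbf Y,\mathbf V)$, where $\mathbf Y\in\{0,1\}^{R_{\mathbf b}}$ and $\mathbf V=(V_{b_i})_{i\le n}$. Draw $\hat X$ from $\hat p_w$, draw $(Y_{b_i},V_{b_i})$ independently from $\kappa_{b_i}$ for $i\le n$, and fill the new positions with independent fair bits. By (P2), $(\mathbf Y,\mathbf V)$ is uniform.

Choose a random *seed* $C$, and define a law $\Sigma_{w,C}$, as follows.

- In case (a), let the $C(w,x)$ be independent samples of $\mathbf Y$ given $\hat X=x$ under $\Sigma_w$. Draw $\hat X$ from $\hat p_w$ and set $\mathbf Y=C(w,\hat X)$.
- In case (b), let the $C(\mathbf y)$ be independent uniform samples of $\mathbf V$, not depending on $w$. Draw $\mathbf Y$ uniformly, set $\mathbf V=C(\mathbf Y)$, and draw $\hat X$ from $\Sigma_w(\cdot\mid\mathbf Y,\mathbf V)$.

In both cases $\mathbb E_C\Sigma_{w,C}=\Sigma_w$.

We want $\hat X$ to have law $\hat p_w$ and $\mathbf Y$ to be uniform. One of these holds exactly. The other holds up to an error whose mean over $(w,C)$ is $O(\eta)$, by Lemma 4.4 and (5.6):

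- In case (a), take $\alpha=\hat p_w$, $\beta$ uniform, $c=2^{-r-\gamma}$ and $c'=2^{-r}$.
- In case (b), take $\alpha$ uniform, $\beta$ the marginal of $\hat p_w$ on the first $n$ blocks, $c=2^{-r}$ and $c'=2^{-r+\gamma}$. The other blocks of $\hat X$ are independent and already have the correct law.

Correct the inexact coordinate by a maximal coupling. Subdividing the intervals $\chi_{\hat p_w}^{-1}(x)$ realizes the corrected law of $(\hat X,\mathbf Y)$ as that of $(\chi_{\hat p_w}(u),\psi_{\mathbf b}(u,w))$ for uniform $u$. For every seed, this defines a map $\psi_{\mathbf b}$ of the kind required in a scheme.

In case (a), (5.5) gives
$$\mathbb P\big(\mathbf Y\ne C(X_{W_{\mathbf b}},X_{\mathbf b})\big)=O(\eta).\tag{5.7}$$
In case (b), $\mathbf V=C(\mathbf Y)$ still holds exactly.

**Step 6: comparison.** Take the seeds independently, given $Z$. For each old block that is not among the first $n$ of a group, let $V_b$ be a further independent uniform seed. Given $(Z,t,X)$, the outputs of different new blocks are independent. We compare them with the local model.

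Consider a group. Given $(Z,t,X_{<\mathbf b})$, the pair $(U_{\mathbf b},C)$ has its law given $Z$ alone. So $(\hat X,\mathbf Y,\mathbf V)$ has conditional law within $O(\eta)$ of $\Sigma_w$, in mean. By (5.5), we may replace $\hat X$ by $X_{\mathbf b}$ and $\hat p_w$ by $p_{\mathbf b}$ at a cost of $O(\eta)$. Once $X_{\le\mathbf b}$ is given, the rest of $X$ carries no further information about $(U_{\mathbf b},C)$. Hence, given $(Z,t,X)$, the law of $(Y_{b_i},V_{b_i})_{i\le n}$ is within $O(\eta)$ of $\prod_{i\le n}\kappa_{b_i}$, in mean.

Next consider a good block that is not active. By (P3), $R_b$ is empty. By (P2), $I(V_b;X_{W'_b\cup b})\le H_b<\eta$ under $\pi_b$. So $\kappa_b$ is within $\sqrt{2\eta}$ of the uniform law, in mean.

The remaining old blocks are not good, were set aside, or are among the last $N-n$ of a group. They have density $O(\eta)$. All test expectations are therefore within $O(\sqrt\eta)$ of the original ones.

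Finally, use Lemma 4.3 to make the seeds functions of $Z$. We can keep the test estimates and, in case (a), the bound supplied by (5.7) at the position $a$. The result is a scheme.

In case (a), $Y_a$ now equals a function of $(Z,X)$ with probability $1-O(\eta)$. In case (b), $\tau^0$ and $V$ are functions of $(Z,Y)$, so $\Xi$ is too. It can be approximated using finitely many coordinates of $Y$. Taking $\eta$ small proves the proposition. ∎

## 6. Proof of Theorem A

We use Tucker-Drob's theorem [TD]: in a nontrivial mixing action, almost every stabilizer equals one fixed finite normal subgroup. In particular, faithful mixing actions are free.

### 6.1. The forest is Bernoulli

Assume that $\Gamma$ is not virtually cyclic, so $d\ge3$. We choose an orbit $E_1$ of edges on which $\Gamma$ acts faithfully, such that at least two edges at $o$ lie outside $E_1$. The orbit of type $j$ contains one edge at $o$ if $\bar j=j$, and two otherwise. The action on it is faithful unless $\bar j=j$ and $s_j$ is central.

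- If $d\ge4$, take any $s_j$ that is not a central involution.
- If $d=3$, take $j=\bar j$ with $s_j$ noncentral. Such a $j$ exists, since otherwise $\Gamma$ would be cyclic modulo a finite central subgroup.

With positive probability no rotor points to $o$, because pasts are finite. Given this event and all other rotors, $\rho(o)$ is uniform. This holds under $\mu_\Lambda$ and passes to the limit. It follows that every edge has inclusion probability in $(0,1)$, and that $T$ is not a function of $Z:=T\cap E_1$.

Distinct edges are nonpositively correlated by (F1), so their indicators are not almost surely equal. The action on $Z$ is therefore faithful. It is mixing, hence free and ergodic.

By Lemma 4.2, $T\setminus E_1$ is determinantal given $Z$, with an equivariant kernel. The proof of that lemma applies to edges, with $[F]$ the projection onto the antisymmetric functions in $\ell^2(\Gamma\times\{1,\dots,d\})$ supported on $F$. Over a free base, we can orient every edge equivariantly. This turns an edge process into a process on $\Gamma\times\{1,\dots,d\}$, with unused orientations never occupied.

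Theorem C now gives $T\cong Z\times B$ for a Bernoulli shift $B$ of finite base entropy. Since $T$ is not a function of $Z$, the shift $B$ is nontrivial, hence free and ergodic.

Apply Theorem C again, with $B$ as the base and $Z$ as the determinantal process. This gives
$$T\cong B\times Z\cong B\times B',$$
which is a Bernoulli shift of finite base entropy.

In the transient case, Theorem B gives $X_f\cong T$.

### 6.2. The recurrent cases

Let $\Gamma_0\cong\mathbb Z^k$ have finite index in $\Gamma$, with $k\in\{1,2\}$. As a $\mathbb Z\Gamma_0$-module, the dual of $X_f$ is the cokernel of a square matrix. Let $p$ be its determinant.

A unitary character $\chi$ is a zero of $p$ exactly when there is a nonzero $\chi$-equivariant harmonic function on $\Gamma$. Such a function attains its maximum modulus, so it is constant. Thus the trivial character is the only unitary zero of $p$.

In particular $p\ne0$, and the module has projective dimension at most one. By the Auslander–Buchsbaum formula, its associated primes have height one. They are therefore exactly the primes generated by the irreducible factors of $p$.

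If $k=1$, write $\mathbb Z\Gamma_0=\mathbb Z[y^{\pm1}]$. Then $y-1$ divides $p$, so $\Gamma_0$ fixes a nontrivial character of $X_f$. Hence $X_f$ is not mixing, whereas $T$ is. This proves part 2.

If $k=2$, no factor of $p$ is a generalized cyclotomic polynomial, since such polynomials have infinitely many unitary zeros. So the $\Gamma_0$-action has completely positive entropy [S, Theorems 18.1, 19.5 and 20.8] and is Bernoulli [RS]. Let $\pi:\Omega^{\Gamma_0}\to X_f$ be a $\Gamma_0$-isomorphism from a Bernoulli shift. For $\omega\in\Omega^\Gamma$, consider
$$\sum_{g\Gamma_0\in\Gamma/\Gamma_0}g\,\pi\big((g^{-1}\omega)|_{\Gamma_0}\big).$$
This is well defined and $\Gamma$-equivariant. Its summands are independent and Haar distributed. So $X_f$ is a factor of a Bernoulli shift over $\Gamma$, and is mixing.

The action is also faithful. If $g\ne o$ acted trivially, then $\delta_o-\delta_g=\Delta h$ for some nonzero finitely supported $h:\Gamma\to\mathbb Z$. Sum $\Delta h$ over a nonempty one of the sets $\{h>0\}$ and $\{h<0\}$. At least two edges leave any nonempty finite set, so the sum has absolute value at least $2$, a contradiction.

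Thus $X_f$ is a free factor of a Bernoulli shift over an amenable group, and it has the same entropy as $T$ by [BL]. By Ornstein and Weiss [OW], it is Bernoulli and isomorphic to $T$.

### 6.3. The entropy

Suppose $\Gamma$ is sofic. By the maximum principle, $f$ is injective on $\ell^2(\Gamma)$, so $X_f$ has sofic entropy $\log\det f$ [H1]. The sofic entropy of a Bernoulli shift is its base entropy [B1]. This identifies the base entropy and completes the proof. ∎
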